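\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{subproof}[1][\proofname]{\begin{proof}[#1]}{\end{proof}}

\newcommand{\Hm}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}

\title[Actions of homeomorphism groups have infinite entropy]{Every non-trivial action of the homeomorphism group of a manifold of dimension at least two has infinite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a connected manifold of dimension at least two, and let $\Hm_{c0}(M)$ be the group of its homeomorphisms that are compactly isotopic to the identity. We exhibit an element of $\Hm_{c0}(M)$ which has infinite topological entropy in every non-trivial continuous action of this group on a compact space. It follows that the group has no non-trivial tame action and no non-trivial isometric representation on a Banach space not containing $\ell^1$. This answers in the negative the question of Glasner and Megrelishvili of whether every Polish group embeds in the isometry group of such a space. We also construct an abelian Polish group without non-trivial tame actions.
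\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

We start by fixing some terminology.

\begin{definition}
A flow of a topological group $G$ is a compact Hausdorff space $Y$ with a jointly continuous action of $G$. It is trivial if $G$ fixes every point. A function $F\in C(Y)$ is tame if every sequence of translates $F\circ g_j$, $g_j\in G$, has a pointwise convergent subsequence. The flow is tame if every $F\in C(Y)$ is tame.
\end{definition}

Manifolds will be topological, second countable and without boundary, and Banach spaces will be real. We write $\Hm(M)$ for the homeomorphism group of $M$ with the compact-open topology. We write $\Hm_{c0}(M)$ for the subgroup of elements joined to the identity by a compactly supported isotopy. This subgroup is simple when $M$ is connected.

De la Nuez Gonz\'alez proved in \cite{dlN1} that for a surface $M$ the group $\Hm_{c0}(M)$ has no Hausdorff group topology strictly coarser than the compact-open one. In \cite{dlN2} he extended this to smoothable manifolds of dimension at least $5$. For these groups, then, a non-trivial flow $Y$ retains all of the topology of the group: the map $\Hm_{c0}(M)\to\Hm(Y)$ is a topological embedding. It is natural to ask whether $Y$ must also retain the dynamical complexity of the action on $M$. Our main result says that it must.

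\begin{theorem}\label{t: main}
Let $M$ be a connected manifold of dimension at least $2$. There is an element $g_0\in\Hm_{c0}(M)$, supported in a ball, which has infinite topological entropy in every non-trivial flow of $\Hm_{c0}(M)$.
\end{theorem}

No smooth structure is needed, dimensions $3$ and $4$ are included, and nothing is assumed about the flow. The statement fails in dimension $1$, since homeomorphisms of the circle have zero entropy.

\begin{corollary}\label{c: tame}
Let $M$ be as above and let $\Hm_{c0}(M)\leq G\leq\Hm(M)$.
\begin{enumerate}
\item Every tame function on a flow of $G$ is invariant under $\Hm_{c0}(M)$.
\item In any strongly continuous representation of $G$ by linear isometries of a Banach space, the orbit of each vector not fixed by $\Hm_{c0}(M)$ contains a sequence equivalent to the standard basis of $\ell^1$.
\end{enumerate}
\end{corollary}

Every Polish group embeds in the linear isometry group of some separable Banach space, and it is an old problem to decide how well behaved that space can be. Megrelishvili \cite{Me} showed that the group $\Hm_+[0,1]$ of increasing homeomorphisms of the interval has no non-trivial isometric representation on a reflexive space. Glasner and Megrelishvili \cite{GM08} extended this to Asplund spaces.

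The next class in this hierarchy is that of Rosenthal spaces, those not containing $\ell^1$, whose dynamical counterparts are the tame flows \cite{GM12}. Here the earlier example is of no use, because $\Hm_+[0,1]$ does embed in the isometry group of a Rosenthal space. Glasner and Megrelishvili asked whether every Polish group does (see \cite{GM14,GM18}). The closest result known to us is due to Ibarluc\'ia \cite{Ib}: on the isometry group of the Urysohn sphere, a tame function which is uniformly continuous on both sides is constant. This does not decide the question, since matrix coefficients are in general uniformly continuous on one side only.

By Corollary \ref{c: tame} the answer is negative, and the homeomorphism group of any closed surface is a counterexample. In particular:

\begin{corollary}\label{c: universal}
The homeomorphism group of the Hilbert cube does not embed, as a topological group, in the isometry group of a Rosenthal space. The isometry group of the Urysohn sphere contains an element with infinite entropy in every non-trivial flow, and so has no non-trivial tame flow.
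\end{corollary}

As in \cite{dlN1}, the automatic continuity theorems of Rosendal \cite{Ros} and Mann \cite{Ma} turn these results into statements about the abstract group.

\begin{corollary}\label{c: abstract}
Let $M$ be a closed connected manifold of dimension at least $2$.
\begin{enumerate}
\item If $Y$ is compact and metrizable, every non-trivial homomorphism $\Hm_{c0}(M)\to\Hm(Y)$ sends $g_0$ to a map of infinite entropy.
\item Every homomorphism from $\Hm_{c0}(M)$ to the linear isometry group of a separable Rosenthal space is trivial.
\end{enumerate}
\end{corollary}

For actions on finite-dimensional manifolds, Chen and Mann \cite{CM} classify the possible orbits. Theorem \ref{t: main} concerns arbitrary compact spaces, where no such classification is available.

A variant of our argument shows that non-commutativity is not needed in order to rule out tame flows.

\begin{theorem}\label{t: abelian}
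The Banach space $c_0$ has a discrete subgroup $\Gamma$ such that $c_0/\Gamma$ has no non-trivial tame flow and no non-trivial strongly continuous isometric representation on a Rosenthal space. The quotient is a non-trivial Polish group with a dense cyclic subgroup.
\end{theorem}

We are not aware of an earlier abelian example even for reflexive spaces. It was known that $c_0$ does not embed in the isometry group of a reflexive space; see Ferri and Galindo \cite{FG}, who build on Raynaud \cite{Ra}. The use of quotients by discrete subgroups to eliminate representations follows Banaszczyk \cite{Ba}, who treated unitary representations.

\medskip
\paragraph{\bf Outline of the proof}
We fix a flow $Y$ in which $g_0$ has finite entropy. Section \ref{s: preliminaries} defines $g_0$ and attaches to each $y\in Y$ a subset of a chart of $M$, its carrier, which records where homeomorphisms can move $y$.

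Section \ref{s: walls} contains the main step. We move $y$ by small, independent, random homeomorphisms supported in many thin slabs, which are shifted along by a conjugate of $g_0$. Finiteness of the entropy forces the resulting point to forget one of the random choices. This is a finitary form of Furstenberg's disjointness of zero entropy and Bernoulli systems \cite{Fu}. We deduce that every point is a limit of points whose carrier is finite inside a fixed cube.

In Section \ref{s: isolated} we show that an isolated point of a carrier produces an equivariant copy of a ball inside $Y$, in the spirit of \cite{CM}. This is incompatible with finite entropy. Section \ref{s: conclusion} deduces Theorem \ref{t: main} and its corollaries. Section \ref{s: abelian} proves Theorem \ref{t: abelian} and is independent of the main argument.

\section{Preliminaries}\label{s: preliminaries}

\paragraph{\bf Homeomorphism groups}
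The first part of the following is the fragmentation theorem of Edwards and Kirby \cite{EK}. The second is obtained by combining it with \cite{An,Fi}.

\begin{fact}\label{f: simple}
Let $N$ be a manifold. For any open cover $\{U_i\}$ of $N$, the group $\Hm_{c0}(N)$ is generated by the subgroups $\Hm_{c0}(U_i)$. If $N$ is connected, then $\Hm_{c0}(N)$ is simple.
\end{fact}

\begin{fact}[\cite{Me}]\label{f: unitary}
Every strongly continuous unitary representation of $\Hm_+[0,1]$ is trivial.
\end{fact}

Fix a connected manifold $M$ of dimension $n\geq2$ and identify an open subset of $M$ with $\R^n$. Put
\[
C=(-3,3)^n,\qquad K=[-1,1]^n .
\]
For $U\subseteq C$ open we write $H_U=\Hm_{c0}(U)$, viewed as a subgroup of $\Hm_{c0}(M)$, and we let $H=H_C$. For $g\in H$ let
\[
|g|=\sup_{p\in C}\|g(p)-p\| .
\]
This quantity is subadditive and satisfies $|g^{-1}|=|g|$. It defines the topology that $H$ inherits from $\Hm(M)$. By subdividing isotopies one sees that, for any $\rho>0$, the group $H_U$ is generated by its elements with $|g|\leq\rho$.

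\begin{observation}\label{o: measure}
Let $Y$ be a flow of $H$, let $O\subseteq C$ be an open box, and let $\nu$ be an $H_O$-invariant Radon probability measure on $Y$. Then $H_O$ fixes every point in the support of $\nu$.
\end{observation}

\begin{proof}
The unitary representation of $H_O$ on $L^2(\nu)$ is strongly continuous, because continuous functions are dense. The radial homeomorphisms of a spherical shell in $O$ form a copy of $\Hm_+[0,1]$ in $H_O$, and this copy acts trivially by Fact \ref{f: unitary}. Since $H_O$ is simple, the whole representation is trivial.

So for $F\in C(Y)$ and $w\in H_O$ we have $F\circ w=F$ almost everywhere, and hence everywhere on the support of $\nu$.
\end{proof}

\paragraph{\bf Entropy and information}
Topological entropy is defined by means of open covers, so metrizability plays no role. If a homeomorphism $T$ of $Y$ has finite entropy $h$ and $\mathcal U$ is a finite open cover, then for all large $N$ the cover $\bigvee_{k=0}^{N-1}T^{-k}\mathcal U$ has a subcover with at most $e^{N(h+1)}$ members. Entropy is invariant under conjugacy and does not increase on passing to a closed invariant subset.

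The next lemma is a standard piece of information theory; see \cite{CT} for the inequalities used.

\begin{lemma}\label{l: information}
Let $\omega_1,\dots,\omega_q$ be independent random variables, uniformly distributed on a finite set $W$. Let $\alpha$ be a random variable on the same probability space taking at most $e^A$ values. Then there is an index $i$ such that for all $w\in W$ and all functions $f$ with values in $[0,1]$,
\[
\bigl|\E[f(\alpha)\mid\omega_i=w]-\E[f(\alpha)]\bigr|\leq\sqrt{|W|A/q}.
\]
\end{lemma}

\begin{proof}
By independence, the mutual informations satisfy
\[
\sum_i I(\omega_i;\alpha)\leq I(\omega_1,\dots,\omega_q;\alpha)\leq A .
\]
Choose $i$ with $I(\omega_i;\alpha)\leq A/q$. This number is the average over $w\in W$ of the relative entropy of the law of $\alpha$ given $\omega_i=w$ with respect to the law of $\alpha$. Each of these relative entropies is therefore at most $|W|A/q$, and Pinsker's inequality gives the result.
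\end{proof}

\paragraph{\bf Tame functions}
The following two facts are needed only to derive the corollaries and the statement on representations in Theorem \ref{t: abelian}.

\begin{fact}[see \cite{KL}]\label{f: zero}
If a homeomorphism of a compact metrizable space generates a tame flow of $\Z$, then it has zero entropy.
\end{fact}

\begin{fact}[\cite{Ro}]\label{f: rosenthal}
Every bounded sequence in a Banach space has a subsequence which is either weakly Cauchy or equivalent to the standard basis of $\ell^1$.
\end{fact}

\begin{observation}\label{o: dual}
Let $G$ be a topological group and $G'\leq G$. Suppose that every tame function on a flow of $G$ is $G'$-invariant. Then, in any strongly continuous isometric representation of $G$, a vector whose orbit contains no sequence equivalent to the basis of $\ell^1$ is fixed by $G'$.
\end{observation}

\begin{proof}
The unit ball of the dual space, with the weak$^*$ topology, is a flow of $G$. A vector $v$ defines a continuous function on it, whose translates are the functions defined by the vectors in the orbit of $v$. If the orbit contains no $\ell^1$-sequence, then this function is tame by Fact \ref{f: rosenthal}. It is therefore $G'$-invariant, which means that $G'$ fixes $v$.
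\end{proof}

\paragraph{\bf The element $g_0$}
Write points of $\R^n$ as $(s,z)\in\R\times\R^{n-1}$, and let
\[
R=[-1,1]\times[-2,2]^{n-1},\qquad D=(-\tfrac32,\tfrac32)^{n-1}.
\]
Fix a continuous function $\lambda:\R^{n-1}\to[0,1]$ which equals $1$ on $D$ and is supported in $[-2,2]^{n-1}$. For $\phi\in\Hm_+[-1,1]$, extended by the identity, define
\[
\hat\phi(s,z)=\bigl(s+\lambda(z)(\phi(s)-s),\,z\bigr).
\]
This is an element of $H$ supported in $R$. It preserves each segment $[-1,1]\times\{z\}$ and acts on it as $\phi$ when $z\in D$.

Fix $\tau\in\Hm_+[-1,1]$ with $\tau(s)>s$ for all $s\in(-1,1)$. Fix also a closed cube $R'\subseteq C$ disjoint from $R$, and some $b\in H$ supported in $R'$ whose restriction to $R'$ has infinite entropy. To obtain $b$, take disjoint balls in $R'$ shrinking to a point and place the $j$-th power of a horseshoe in the $j$-th ball (compare \cite{Ya}). This is possible because $n\geq2$. We set
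\[
g_0=\hat\tau\, b .
\]

\paragraph{\bf Carriers}
Let $Y$ be a flow of $H$. The carrier of $y\in Y$ is the set $S(y)$ of points $p\in C$ which have no open neighbourhood $U\subseteq C$ such that $H_U$ fixes $y$. It is closed in $C$, and $S(gy)=g(S(y))$ for all $g\in H$. By Fact \ref{f: simple}, for $U\subseteq C$ open,
\begin{equation}\label{e: carrier}
S(y)\cap U=\emptyset\iff H_U\text{ fixes }y .
\end{equation}
In particular, the set of $y\in Y$ with $S(y)\cap U=\emptyset$ is closed.

For $x\in Y$ and $\rho>0$, let $\N_\rho(x)$ be the closure of $\{gx\mid g\in H,\ |g|\leq\rho\}$.

\begin{observation}\label{o: near}
The following hold.
\begin{enumerate}
\item Any neighbourhood of $x$ contains $\N_\rho(x)$ for $\rho$ small enough.
\item If $y\in\N_\rho(x)$, then $\N_\sigma(y)\subseteq\N_{\rho+\sigma}(x)$.
\item If a compact set $P\subseteq C$ is disjoint from $S(x)$, then for $\rho$ small enough it is disjoint from $S(y)$ for all $y\in\N_\rho(x)$.
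\end{enumerate}
\end{observation}

\begin{proof}
The first item follows from the continuity of the action, and the second from the subadditivity of $|\cdot|$.

For the third, take $\rho<d(P,S(x))$ and let $U=\{p\in C\mid d(p,S(x))>\rho\}$. This open set contains $P$ and is disjoint from $S(gx)$ whenever $|g|\leq\rho$. By \eqref{e: carrier} it is disjoint from the carrier of any limit of such points.
\end{proof}

\section{Carriers can be pushed off walls}\label{s: walls}

Throughout this section and the next, $Y$ is a flow of $H$ in which $g_0$ has finite entropy $h$. By a wall we mean a set of the form $\{p\in K\mid p_i=c\}$, where $1\leq i\leq n$ and $c\in[-1,1]$.

We first place a conjugate of $g_0$ along a given wall.

\begin{lemma}\label{l: slabs}
Let $\Pi$ be a wall and $0<\rho<1$. There are an open box $O$ with $\Pi\subseteq O\subseteq C$, a conjugate $g$ of $g_0$ in $H$, and elements $u_1,u_2,\ldots\in H$ such that the elements
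\[
a_{k,l}=g^{-k}u_l\qquad(k\in\Z,\ l\geq1)
\]
satisfy $|a_{k,l}|\leq2\rho$ and the sets $a_{k,l}(O)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $A$ be the map $(s,z)\mapsto(\rho s,z)$ followed by an orientation-preserving isometry which takes coordinate directions to coordinate directions and takes $\{0\}\times[-1,1]^{n-1}$ onto $\Pi$. Then $A(R)\subseteq C$.

The orientation-preserving affine embeddings of $R$ in $C$ form a path-connected space. By isotopy extension, some $v\in H$ agrees with $A$ on $R$. After precomposing $v$ with an element of $H$ which fixes $R$ pointwise and shrinks $R'$, we may assume that $v(R')$ has diameter at most $\rho$. Put $g=vg_0v^{-1}$.

Let $J=(-\frac12,\frac12)$ and $O=A(J\times D)$. Choose disjoint open intervals $J_1,J_2,\ldots$ contained in $(0,\tau(0))$. Choose $\phi_l\in\Hm_+[-1,1]$ with $\phi_l(J)=J_l$, and put $u_l=v\hat\phi_lv^{-1}$. Then
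\[
a_{k,l}(O)=A\bigl(\tau^{-k}(J_l)\times D\bigr),
\]
and these sets are pairwise disjoint.

Finally, $a_{k,l}$ is supported in $A(R)\cup v(R')$. It preserves $v(R')$ and each of the segments $A([-1,1]\times\{z\})$, which have length $2\rho$. Hence $|a_{k,l}|\leq2\rho$.
\end{proof}

\begin{lemma}\label{l: wall}
For any wall $\Pi$, any $x\in Y$ and any $\sigma>0$, there is $y\in\N_\sigma(x)$ with $S(y)\cap\Pi=\emptyset$.
\end{lemma}

\begin{proof}
Take $0<\rho<1$ with $7\rho\leq\sigma$, and let $O$, $g$, $u_l$ and $a_{k,l}$ be given by Lemma \ref{l: slabs}. Being conjugate to $g_0$, the element $g$ has entropy $h$ on $Y$.

\begin{claim}\label{cl: almost}
Let $W\subseteq\{w\in H_O\mid|w|\leq\rho\}$ be a finite set containing $1$. Let $\mathcal F$ be a finite set of continuous functions $Y\to[0,1]$, and let $\epsilon>0$. Then there is a finitely supported probability measure $\nu$ on $\N_\sigma(x)$ such that
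\[
\Bigl|\int F(wy)\,d\nu(y)-\int F(y)\,d\nu(y)\Bigr|\leq4\epsilon
\qquad\text{for all }w\in W,\ F\in\mathcal F .
\]
\end{claim}

\begin{subproof}
Choose an integer $L\geq1$ with $|W|(h+1)/L\leq\epsilon^2$. Next choose a finite open cover $\mathcal U$ of $Y$ such that each of the functions
\[
F\circ u_l^{-1}\qquad(F\in\mathcal F,\ 1\leq l\leq L)
\]
oscillates by at most $\epsilon$ on each member of $\mathcal U$. Finally choose $N$ so large that $\bigvee_{k=0}^{N-1}g^{-k}\mathcal U$ has a subcover $\mathcal V$ with at most $e^{N(h+1)}$ members.

Let $\omega_{k,l}$, for $0\leq k<N$ and $1\leq l\leq L$, be independent and uniformly distributed on $W$. Consider the random element
\[
P=\prod_{k,l}a_{k,l}\,\omega_{k,l}\,a_{k,l}^{-1}\in H .
\]
The factors are supported in the disjoint sets $a_{k,l}(O)$, so they commute. Each of them moves points by at most $5\rho$, and so the same is true of any subproduct.

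Enumerate $\mathcal V$, and let $\alpha$ be its first member containing $Px$. Apply Lemma \ref{l: information} with $q=NL$ and $A=N(h+1)$. It provides a pair $(k,l)$, which we now fix, such that
\begin{equation}\label{e: forget}
\big|\E[f(\alpha)\mid\omega_{k,l}=w]-\E[f(\alpha)]\big|\leq\epsilon
\end{equation}
for all $w\in W$ and all $f:\mathcal V\to[0,1]$.

Let $P'$ be the product $P$ with the factor of index $(k,l)$ omitted, and put $y'=a_{k,l}^{-1}P'x$. The random point $y'$ is independent of $\omega_{k,l}$. It lies in $\N_\sigma(x)$, because $|a_{k,l}^{-1}P'|\leq7\rho$. Let $\nu$ be its law. We have
\[
\omega_{k,l}\,y'=a_{k,l}^{-1}Px=u_l^{-1}g^kPx .
\]

Let $F\in\mathcal F$. The image under $g^k$ of any member of $\mathcal V$ lies in a member of $\mathcal U$. By the choice of $\mathcal U$ there is therefore $f:\mathcal V\to[0,1]$ such that $|F(\omega_{k,l}\,y')-f(\alpha)|\leq\epsilon$ always holds. Conditioning on $\omega_{k,l}=w$ and using \eqref{e: forget}, we obtain
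\[
\Bigl|\int F(wy)\,d\nu(y)-\E[f(\alpha)]\Bigr|\leq2\epsilon\qquad\text{for all }w\in W .
\]
Comparing this with the case $w=1$ proves the claim.
\end{subproof}

The Radon probability measures on $\N_\sigma(x)$ form a weak$^*$ compact set. By Claim \ref{cl: almost}, one of them, say $\nu$, is invariant under all $w\in H_O$ with $|w|\leq\rho$. These elements generate $H_O$, so $\nu$ is $H_O$-invariant.

Let $y$ be any point in the support of $\nu$. By Observation \ref{o: measure} it is fixed by $H_O$, so $S(y)$ is disjoint from $O\supseteq\Pi$.
\end{proof}

\begin{corollary}\label{c: finite}
For any $x\in Y$ and $\sigma>0$, there is $z\in\N_\sigma(x)$ such that $S(z)\cap\mathring K$ is finite.
\end{corollary}

\begin{proof}
Choose walls $\Pi_1,\dots,\Pi_m$, including the faces of $K$, which cut $K$ into open cubes of diameter at most $\sigma/2$. We call these cubes cells.

Put $y_0=x$. Using Lemma \ref{l: wall}, choose successively points $y_j\in\N_{\sigma_j}(y_{j-1})$ with $S(y_j)\cap\Pi_j=\emptyset$. By Observation \ref{o: near}(3) we can take $\sigma_j\leq\sigma/2m$ so small that $S(y_j)$ is still disjoint from $\Pi_1,\dots,\Pi_{j-1}$. Then $y=y_m$ lies in $\N_{\sigma/2}(x)$, and $S(y)\cap K$ is a compact subset of the union of the cells.

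Let $Z$ be the set of centres of the cells. For each $j\geq1$ choose $c_j\in H$, supported in the cells and preserving each of them, which takes $S(y)\cap K$ into the $1/j$-neighbourhood of $Z$. Then $|c_j|\leq\sigma/2$, so any cluster point $z$ of the sequence $c_jy$ lies in $\N_\sigma(x)$.

Every point of $\mathring K\setminus Z$ has an open neighbourhood $U$ which is disjoint from $S(c_jy)$ for all large $j$. By \eqref{e: carrier}, the set $U$ is also disjoint from $S(z)$. Thus $S(z)\cap\mathring K\subseteq Z$.
\end{proof}

\section{Carriers have no isolated points}\label{s: isolated}

So far we have used only the factor $\hat\tau$ of $g_0$. The factor $b$ enters in the next lemma.

\begin{lemma}\label{l: isolated}
For every $y\in Y$, the carrier $S(y)$ has no isolated point.
\end{lemma}

\begin{proof}
Suppose that $B\subseteq C$ is an open round ball with centre $p$ and that $S(y)\cap B=\{p\}$.

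\begin{claim}\label{cl: stabilizer}
If $g\in H_B$ fixes $p$, then it fixes $y$.
\end{claim}

\begin{subproof}
Let $B'\subseteq B$ be a closed ball with centre $p$ containing the support of $g$. For $0<t<1$, let $c_t\in H_B$ be a radial homeomorphism which agrees on $B'$ with the homothety of centre $p$ and ratio $t$.

By changing its radial profile near $p$, we see that $c_t$ is a uniform limit of elements of $H_{B\setminus\{p\}}$. The carriers of $y$ and of $gy$ both meet $B$ only in $p$. By \eqref{e: carrier} and continuity, $c_t$ fixes both $y$ and $gy$. Hence
\[
gy=c_tgy=(c_tgc_t^{-1})\,y .
\]
The element $c_tgc_t^{-1}$ is supported in $c_t(B')$, so it tends to the identity as $t\to0$. It follows that $gy=y$.
\end{subproof}

The group $H_B$ is transitive on $B$. By Claim \ref{cl: stabilizer}, the formula
\[
\iota(g(p))=gy\qquad(g\in H_B)
\]
defines an $H_B$-equivariant map $\iota:B\to Y$. It is injective, since $S(\iota(q))\cap B=\{q\}$ for all $q\in B$. It is continuous, since whenever $q_j\to q$ in $B$ there are $g_j\in H_B$ with $g_j(q)=q_j$ and $|g_j|\to0$.

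The support of $g_0$ is a compact subset of $C$, so $g_0$ is conjugate in $H$ to some $g\in H_B$. The element $g$ preserves a compact set $Q\subseteq B$ on which it is conjugate to $b|_{R'}$. Then $\iota(Q)$ is a closed $g$-invariant subset of $Y$ on which $g$ has infinite entropy. This contradicts the assumption that $g_0$ has finite entropy on $Y$.
\end{proof}

\section{Concluding the proof}\label{s: conclusion}

\begin{proof}[Proof of Theorem \ref{t: main}]
Let $Y$ be a flow of $\Hm_{c0}(M)$ in which $g_0$ has finite entropy, and regard it as a flow of $H$. Let $x\in Y$ and $\sigma>0$.

By Corollary \ref{c: finite} there is $z\in\N_\sigma(x)$ such that $S(z)\cap\mathring K$ is finite. By Lemma \ref{l: isolated} this finite set is empty, so $H_{\mathring K}$ fixes $z$.

Since $\sigma$ was arbitrary, Observation \ref{o: near}(1) shows that $x$ is a limit of fixed points of $H_{\mathring K}$, and so is itself fixed. The kernel of the action therefore contains $H_{\mathring K}$. As $\Hm_{c0}(M)$ is simple, the flow is trivial.
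\end{proof}

\begin{proof}[Proof of Corollary \ref{c: tame}]
Let $F$ be a tame function on a flow of $G$, and let $\mathcal A$ be the closed unital algebra generated by its translates under $\Hm_{c0}(M)$. Sums, products and translates of tame functions are tame, and so are uniform limits, by a diagonal argument. Hence $\mathcal A$ consists of tame functions. It is separable, because $\Hm_{c0}(M)$ is separable and $g\mapsto F\circ g$ is norm continuous.

The spectrum of $\mathcal A$ is thus a tame metrizable flow of $\Hm_{c0}(M)$. By Fact \ref{f: zero}, the element $g_0$ has zero entropy on it. This flow is then trivial by Theorem \ref{t: main}, which proves (1). Item (2) follows from Observation \ref{o: dual}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c: universal}]
By theorems of Uspenskij \cite{Us1,Us2}, each of the two groups contains every Polish group as a topological subgroup, and in particular contains $\Hm_{c0}(S^2)$. The first assertion now follows from Corollary \ref{c: tame}.

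The isometry group of the Urysohn sphere has no proper non-trivial closed normal subgroup \cite{Us2}. If $g_0\in\Hm_{c0}(S^2)$ has finite entropy in one of its flows, then the kernel of that flow contains $\Hm_{c0}(S^2)$, so the flow is trivial. In the same way, Corollary \ref{c: tame} shows that every tame flow of this group is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c: abstract}]
For $M$ closed, every homomorphism from $\Hm_{c0}(M)$ to a separable topological group is continuous \cite{Ma}. This applies to $\Hm(Y)$ with the compact-open topology, and to the isometry group of a separable Banach space with the strong operator topology. The result follows from Theorem \ref{t: main} and Corollary \ref{c: tame}.
\end{proof}

\section{An abelian group without tame flows}\label{s: abelian}

Let $e_1,e_2,\ldots$ be the standard basis of $c_0$. The vectors $e_j$ will play the role of the disjoint slabs in Section \ref{s: walls}. We denote the action of $v\in c_0$ on a point $y$ by $v\cdot y$.

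\begin{lemma}\label{l: c0}
Let $F$ be a tame function on a flow $Y$ of the additive group $c_0$. Then $F(e_j\cdot x)\to F(x)$ for every $x\in Y$.
\end{lemma}

\begin{proof}
Suppose not. After passing to a subsequence of the basis, we have
\[
|F(e_j\cdot x)-F(x)|\geq c>0\qquad\text{for all }j .
\]
By compactness and joint continuity, there is an integer $m\geq1$ such that $|F(v\cdot y)-F(y)|\leq c/3$ for all $y\in Y$ and all $v$ with $\|v\|\leq1/m$. Put $d_j=e_j/m$.

Since $F$ is tame, we may pass to a further subsequence and assume that for each $0\leq i\leq m$ the functions $y\mapsto F(id_j\cdot y)$ converge pointwise to some function $F_i$. Note that $F_0=F$ and that $|F_m(x)-F(x)|\geq c$.

Let $\omega=(\omega_j)_{j\geq1}$ be a sequence of independent fair bits. Let $\mu$ be a weak$^*$ cluster point, as $N\to\infty$, of the laws of the pairs
\[
\Bigl(\bigl(\textstyle\sum_{j\leq N}\omega_jd_j\bigr)\cdot x,\ \omega\Bigr)\in Y\times\{0,1\}^{\mathbb N}.
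\]
For $j\leq N$, changing $\omega_j$ from $0$ to $1$ moves the first coordinate by $d_j$. Passing to the limit, we get for all $j$ and all $0\leq i<m$
\[
\int\omega_j\,F(id_j\cdot y)\,d\mu=\int(1-\omega_j)\,F((i+1)d_j\cdot y)\,d\mu .
\]

Now let $j\to\infty$. By dominated convergence, $F(id_j\cdot y)\to F_i(y)$ in $L^2(\mu)$. The functions $2\omega_j-1$ are orthonormal in $L^2(\mu)$, so $\omega_j\to\frac12$ weakly. We obtain $\int F_i\,d\mu=\int F_{i+1}\,d\mu$ for all $i<m$, and therefore
\begin{equation}\label{e: means}
\int F_m\,d\mu=\int F\,d\mu .
\end{equation}

Every point $y$ in the support of the first marginal of $\mu$ is a limit of points $v\cdot x$ with $\|v\|\leq1/m$. Hence $|F(y)-F(x)|\leq c/3$. Since the group is abelian, we also have $|F(e_j\cdot y)-F(e_j\cdot x)|\leq c/3$ for all $j$, and so $|F_m(y)-F_m(x)|\leq c/3$. Together with \eqref{e: means} this gives $|F_m(x)-F(x)|\leq2c/3$, a contradiction.
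\end{proof}

\begin{proof}[Proof of Theorem \ref{t: abelian}]
Choose vectors $v_j\in\operatorname{span}(e_1,\dots,e_{j-1})$, with $v_1=0$, in such a way that every finitely supported rational vector equals $v_j$ for infinitely many $j$. Let $\Gamma$ be the subgroup generated by the vectors $e_j-v_j$.

The last non-zero coordinate of any non-zero element of $\Gamma$ is an integer, so such an element has norm at least $1$. Thus $\Gamma$ is discrete, and $G=c_0/\Gamma$ is a non-trivial Polish group.

Let $F$ be a tame function on a flow $Y$ of $G$, which we regard as a flow of $c_0$. A finitely supported rational vector $v$ acts on $Y$ in the same way as $e_j$ for infinitely many $j$. By Lemma \ref{l: c0}, we have $F(v\cdot y)=F(y)$ for all $y\in Y$. These vectors are dense, so $F$ is invariant. Hence every tame flow of $G$ is trivial, and the statement about representations follows from Observation \ref{o: dual}.

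It remains to find a dense cyclic subgroup. The images of the spaces $\operatorname{span}(e_1,\dots,e_N)$ in $G$ form an increasing sequence of tori with dense union, and the topological generators of a torus are dense in it. So for each non-empty open set $U\subseteq G$, the elements having a multiple in $U$ form an open dense set. By Baire's theorem, some element generates a dense subgroup of $G$.
\end{proof}

\end{document}
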